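\documentclass[11pt,a4paper,reqno]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amssymb}
\usepackage{hyperref}

\calclayout
\hypersetup{colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\cP}{\mathcal{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Bin}{\mathcal{B}^{\text{in}}}
\newcommand{\Bout}{\mathcal{B}^{\text{out}}}
\newcommand{\We}{\mathrm{We}}
\newcommand{\dd}{\mathop{}\!\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
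\newcommand{\ee}{\mathrm{e}}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\abs}[1]{\left| #1 \right|}
\newcommand{\norm}[1]{\left\| #1 \right\|}

\begin{document}
\allowdisplaybreaks

\title{Classification of two-dimensional bubbles}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We determine all stationary hollow vortices with surface tension in the plane that are bounded by a Jordan curve. At every Weber number, such a bubble is a circle or one of the explicit solutions of Crowdy and Wegmann. This answers a question of Niebel, who proved circularity for $\We\le3$. It follows that the circle is the only solution precisely for $\We\in[0,3]\cup[W_3,W_8)\cup[9,W_9)$, with algebraic numbers $W_3\approx8.183$, $W_8\approx8.375$ and $W_9\approx9.069$. The proof classifies the solutions of a non-local sinh-Gordon equation on the circle, and it also gives the uniqueness of Crapper's capillary waves. Finally, we prove a sharp perimeter--capacity inequality and show that the associated variational problem has a minimiser among rectifiable Jordan domains if and only if $\We<30\sqrt2/7$. For $3<\We<30\sqrt2/7$, the minimiser is the two-fold symmetric bubble.
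\end{abstract}

\maketitle

\section{Introduction}
A planar gas bubble $\Bin(t)$ inside an ideal liquid $\Bout(t)=\R^2\setminus\overline{\Bin(t)}$ moves according to the \emph{free boundary Euler equations} with \emph{surface tension}
\begin{equation*}
\begin{aligned}
\rho(\partial_tU+(U\cdot\nabla)U)+\nabla P&=0, &\qquad \nabla\cdot U&=0 &&\quad\mbox{ in }\Bout(t),\\
-P&=\sigma\kappa, & U\cdot n&=V_n &&\quad\mbox{ on }\cS(t)=\partial\Bin(t).
\end{aligned}
\end{equation*}
The liquid has velocity $U$, density $\rho>0$ and pressure $P$, measured relative to the gas, and $\sigma>0$ is the coefficient of surface tension. We write $n$ for the outer unit normal of $\Bin$, $V_n$ for the normal speed of the interface, and $\kappa$ for its curvature, which equals $1$ for the unit disc.

\subsection*{Stationary bubbles}
Suppose that the flow is steady and irrotational, that it is at rest at infinity, and that it has circulation $2\pi\alpha$ around a bubble of area $\pi R^2$. After scaling, the only remaining parameter is the \emph{Weber number} $\We=\rho\alpha^2/(\sigma R)\ge0$. By Bernoulli's law, the stream function satisfies the \emph{overdetermined free boundary value problem}
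\begin{equation}\label{eq:ofbvp}
\begin{aligned}
-\Delta\psi&=0 &&\quad\mbox{ in }\Bout\\
\psi&=0 &&\quad\mbox{ on }\cS\\
\psi(x)&=\log\abs{x}+O(1) &&\quad\mbox{ as }\abs{x}\to\infty\\
-\frac12\We(\partial_n\psi)^2+\kappa&=\lambda &&\quad\mbox{ on }\cS.
\end{aligned}
\end{equation}
The unknowns are $\psi$, the constant $\lambda\in\R$, and the Jordan curve $\cS$, which is of class $C^{1,1}$ and encloses area $\pi$.

\subsection*{The solutions of the overdetermined problem}
Unit circles solve \eqref{eq:ofbvp} at all Weber numbers. The other known solutions are due to Crowdy \cite{Crowdy1999} for $m=2$ and to Wegmann and Crowdy \cite{WC} for all integers $m\ge2$. They come from the maps
\begin{equation}\label{eq:CW}
\Phi_{m,b}(\zeta)=\zeta+\frac{4mb\zeta}{(m-1)(\zeta^m+(m-1)b)},
\qquad
\Phi_{m,b}'(\zeta)=\left(\frac{\zeta^m-(m+1)b}{\zeta^m+(m-1)b}\right)^2.
\end{equation}
As long as $b>0$ stays below a pinching value $b_m^*$, recalled in Section \ref{sec:cw}, the image of the unit circle is a Jordan curve. We denote by $\cS_{m,b}$ its dilate of area $\pi$.

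Niebel \cite[Thm.~1.1]{Niebel} proved that only circles solve \eqref{eq:ofbvp} when $\We\le3$. He asked whether there are solutions besides the circles and the curves $\cS_{m,b}$ \cite[Rem.~5.8]{Niebel}. Our main result is that there are none.

\begin{theorem}\label{thm:main}
Every non-circular curve $\cS$ which solves \eqref{eq:ofbvp} for some $\We\ge0$ coincides, after a translation and a rotation, with $\cS_{m,b}$ for some $m\ge2$ and $0<b<b_m^*$.
\end{theorem}

The proof occupies Sections \ref{sec:reduction} and \ref{sec:classification}. A conformal map turns \eqref{eq:ofbvp} into the case $\gamma=1$ of the equation
\begin{equation}\label{eq:sinh}
\Lambda u=\gamma+2a\sinh u,\qquad a>0,
\end{equation}
on the unit circle, where $\Lambda=(-\partial_t^2)^{1/2}$. To a solution $u$ we attach a one-parameter family of Riccati equations in the disc. A continuity argument selects a parameter for which the Riccati equation transforms $u$ into a solution of $\Lambda v=-\gamma-2a\sinh v$. The sign has been reversed, so the maximum principle now applies and $v$ is constant. What remains is an ordinary differential equation with constant coefficients.

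The classification allows us to find all Weber numbers at which the circle is globally rigid.

\begin{theorem}\label{thm:weber}
The unit circles are the only solutions of \eqref{eq:ofbvp} if and only if
\[
\We\in[0,3]\cup[W_3,W_8)\cup[9,W_9).
\]
Here
\[
W_3=\frac{4(3-\sqrt2)}{(5-2\sqrt2)\sqrt{16\sqrt2-45/2}}\approx8.183
\]
is the Weber number at which the three-fold branch pinches, and $W_8\approx8.375$ and $W_9\approx9.069$ are the least Weber numbers on the branches $m=8$ and $m=9$.
\end{theorem}

Non-circular solutions were known to exist for all $\We\ge10$ \cite[Prop.~4.2]{Niebel}, and the two gaps left by the explicit branches had been observed numerically \cite[Rem.~4.3]{Niebel}. We prove Theorem \ref{thm:weber} in Section \ref{sec:cw}.

\subsection*{Variational bubbles}
Let $\cJ$ be the class of compact sets of area $\pi$ that are bounded by a rectifiable Jordan curve. Writing $\cP$ for the boundary length and $\capa$ for the logarithmic capacity, we consider
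\[
\F_{\We}(E)=\cP(E)-\pi\We\log\capa(E),\qquad E\in\cJ.
\]
Its smooth critical points are the solutions of \eqref{eq:ofbvp}. By \cite[Sec.~5]{Niebel}, the disc is a minimiser exactly when $\We\le3$, both in $\cJ$ and in the subclass of convex sets. For $\We>3$, the existence of minimisers in $\cJ$ and their shape were left open there. We settle both questions.

\begin{theorem}\label{thm:var}
Let $\We\ge0$. The functional $\F_{\We}$ has a minimiser in $\cJ$ if and only if $\We<30\sqrt2/7\approx6.061$. For $3<\We<30\sqrt2/7$, the minimiser is unique up to rigid motions, and its boundary is the curve $\cS_{2,b}$ with Weber number $\We$.
\end{theorem}

Existence and uniqueness follow from the inequality
\begin{equation}\label{eq:sharp}
\cP(E)\ge2\pi\Bigl(\sqrt{18\capa(E)^2-2}-3\capa(E)\Bigr),\qquad E\in\cJ,
\end{equation}
which is an equality along the whole two-fold branch. It sharpens the bound $\cP(E)\ge2\pi(\sqrt{5\capa(E)^2-1}-\capa(E))$ of \cite[Prop.~5.1]{Niebel}. For non-existence, we show that minimisers are smooth and then apply Theorem \ref{thm:main}. This is done in Section \ref{sec:var}.

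\subsection*{Literature}
Problem \eqref{eq:ofbvp} also describes charged conducting drops. The complex form of the equilibrium condition that appears in Section \ref{sec:var} goes back to Garabedian \cite{Garabedian} and was developed by Khavinson, Solynin and Vassilev \cite{KSV}. Hayford and Wang \cite{HW} studied the first explicit branches in that setting, and they note that the two-fold branch was found independently by Zubarev. The variational problem for convex sets was treated by Goldman, Novaga and Ruffini \cite{GNR}. Kunz, Tanveer and Crowdy \cite{KTC} recently proved existence and local uniqueness for bubbles with an additional straining flow.

For $\gamma=0$, equation \eqref{eq:sinh} governs periodic pure capillary waves on deep water, and Crapper \cite{Crapper} found explicit solutions. Okamoto \cite{Okamoto} proved that they are unique among solutions with a certain positivity property. The same equation occurs in corrosion modelling, where Bryan and Vogelius \cite{BV} gave explicit solutions on the disc. Theorem \ref{thm:sinh} below lists all solutions, with no positivity or symmetry assumption.

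Several ingredients of our proof have precedents. Riccati equations were used by Tanveer \cite{Tanveer} and Crowdy \cite{Crowdy2000} to continue capillary free surfaces analytically. The free parameter and the invariant circles of Section \ref{sec:classification} are modelled on B\"acklund transformations and on integrable boundary conditions in the sense of Sklyanin \cite{Sklyanin}. Amick and Toland \cite{AT} proved uniqueness for the Benjamin--Ono equation by reducing a nonlinear Neumann problem to a complex differential equation.

\section{Conformal and geometric identities: reduction to the unit circle}\label{sec:reduction}

This section recalls the conformal formulation of \cite{WC,Niebel}. Let $\D\subset\CC\simeq\R^2$ be the open unit disc and $\T=\partial\D$. Functions on $\T$ are also viewed as functions of $t$, where $z=\ee^{\ii t}$, and $\Lambda\ee^{\ii jt}=\abs j\ee^{\ii jt}$. If $f$ is holomorphic in $\D$ and smooth up to $\T$, then
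\begin{equation}\label{eq:CR}
zf'=-\ii\partial_tf,\qquad \Lambda\re f=\partial_t\im f=\re(zf')\qquad\text{on }\T.
\end{equation}

Let $E$ be a compact set bounded by a rectifiable Jordan curve. Let $\Phi$ map $\{\abs\zeta>1\}$ conformally onto $\CC\setminus E$, with $\Phi(\zeta)/\zeta\to c>0$ at infinity, and put
\[
G(z):=\Phi'(1/z)=c+\sum_{j\ge2}G_jz^j,\qquad z\in\D.
\]
Then $G$ has no zeros and lies in the Hardy space $H^1$. The map $\Phi$ extends to a homeomorphism of the closures which is absolutely continuous on $\T$, and
\begin{equation}\label{eq:geometry}
\capa(E)=c,\qquad \cP(E)=\int_0^{2\pi}\abs{G}\dd t,\qquad
\abs E=\pi\Bigl(c^2-\sum_{j\ge2}\frac{\abs{G_j}^2}{j-1}\Bigr).
\end{equation}
These facts are classical; see \cite[Ch.~3]{Duren} and \cite[Lemmas~3.1 and~5.3]{Niebel}.

Now let $\cS=\partial E$ be of class $C^{1,1}$ and set $u:=\log\abs G$ on $\T$. By the Kellogg--Warschawski theorem \cite[Thms.~3.5 and~3.6]{Pommerenke}, $\log G$ is H\"older continuous on $\overline\D$. The first three conditions in \eqref{eq:ofbvp} say that $\psi(\Phi(\zeta))=\log\abs\zeta$. At the point $\Phi(1/z)$, $z\in\T$, we therefore have
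\begin{equation}\label{eq:normal}
n=\bar z\,\frac{G}{\abs G},\qquad \partial_n\psi=\ee^{-u},\qquad \kappa=\ee^{-u}(1-\Lambda u).
\end{equation}
The last formula results from differentiating the Lipschitz function $\arg n=\im\log G-t$. Hence the jump condition, the last line of \eqref{eq:ofbvp}, is equivalent to
\begin{equation}\label{eq:jump}
\Lambda u=1-A\ee^{-u}-\lambda\ee^{u},\qquad A:=\frac{\We}2.
\end{equation}
Inverting $\Lambda$ gains one derivative in H\"older spaces, so $u$ is smooth whenever \eqref{eq:jump} holds.

We need the sign of $\lambda$. The following argument is the one in \cite[Sec.~2]{Niebel}.

\begin{lemma}\label{lem:sign}
For a non-circular solution of \eqref{eq:ofbvp}, the function $u$ is not constant, $A>0$ and $\lambda<0$.
\end{lemma}

\begin{proof}
If $u$ is constant, then so is $G$. If $A=0$, then $\kappa$ is constant. In both cases $\cS$ would be a circle.

Let $\ell:=\cP(E)/(2\pi)$, which is the mean of $\ee^u$. We integrate the jump condition against $x\cdot n$ over $\cS$. The integrals of $x\cdot n$ and $\kappa\,x\cdot n$ are $2\pi$ and $2\pi\ell$, and the mean value property at infinity gives
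\[
\int_\cS(x\cdot n)(\partial_n\psi)^2\dd\cH^1=\re\int_0^{2\pi}\frac{\Phi(\ee^{\ii t})}{\ee^{\ii t}\Phi'(\ee^{\ii t})}\dd t=2\pi.
\]
Thus $\ell=A+\lambda$. By the Cauchy--Schwarz inequality, the mean of $\ee^{-u}$ is strictly larger than $1/\ell$. Averaging \eqref{eq:jump} therefore gives $\ell>A+\lambda\ell^2$. It follows that $\lambda(\ell^2-1)<0$, and $\ell\ge1$ by the isoperimetric inequality.
\end{proof}

\section{Global classification of the solutions}\label{sec:classification}

We solve \eqref{eq:sinh} for all $\gamma\ge0$. Negative values of $\gamma$ are covered by replacing $u$ with $-u$.

\begin{theorem}\label{thm:sinh}
Let $\gamma\ge0$ and $a>0$. The non-constant smooth solutions $u\colon\T\to\R$ of \eqref{eq:sinh} are exactly the rotations of the functions
\begin{equation}\label{eq:explicit}
u(z)=\log c+2\log\abs{\frac{1-sz^m}{1+ksz^m}},\qquad k=\frac{m-\gamma}{m+\gamma},
\end{equation}
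where $m>\gamma$ is an integer and $s\in(0,1)$, $c>0$ satisfy
\begin{equation}\label{eq:parameters}
4a^2=(m^2-\gamma^2)\frac{(1-s^2)(1-k^2s^2)}{(1+ks^2)^2},\qquad c^2=\frac{k(1-k^2s^2)}{1-s^2}.
\end{equation}
\end{theorem}

Let $u$ be a smooth solution of \eqref{eq:sinh}. Let $L$ be holomorphic in $\D$ with $\re L=u$ on $\T$. It is smooth on $\overline\D$. We set $h:=zL'-\gamma$, so that \eqref{eq:sinh} and \eqref{eq:CR} give
\begin{equation}\label{eq:h}
h=2a\sinh u-\ii\partial_tu\qquad\text{on }\T.
\end{equation}
For $\nu>0$ we study the Riccati equation
\begin{equation}\label{eq:riccati}
zw'=hw+\nu(1-w^2)\qquad\text{in }\D.
\end{equation}
At the origin, a holomorphic solution must equal a root of $\nu w^2+\gamma w-\nu$. These roots are
\[
w_\pm:=\frac{-\gamma\pm m_\nu}{2\nu},\qquad m_\nu:=\sqrt{\gamma^2+4\nu^2},
\]
and $w_-<0<w_+$. We denote by $\cA$ the disc algebra, that is, the space of continuous functions on $\overline\D$ that are holomorphic in $\D$, with the supremum norm.

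\begin{lemma}\label{lem:family}
There are $p_\nu,q_\nu\in\cA$, depending continuously on $\nu>0$, with the following properties.
\begin{enumerate}
\item[(i)] The functions $p_\nu$ and $q_\nu$ have no common zero in $\overline\D$.
\item[(ii)] The meromorphic function $w_\nu:=p_\nu/q_\nu$ solves \eqref{eq:riccati}, and $w_\nu(0)=w_+$.
\item[(iii)] As $\nu\to\infty$, both $p_\nu$ and $q_\nu$ converge in $\cA$ to $\ee^{(L-L(0))/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We solve the linear system
\begin{equation}\label{eq:linear}
zY'=M_\nu Y+zL'BY,\qquad
M_\nu:=\nu\begin{pmatrix}w_-&1\\1&-w_+\end{pmatrix},\qquad
B:=\begin{pmatrix}1&0\\0&0\end{pmatrix},
\end{equation}
for $Y=(p,q)^{\top}$. Since $\nu(w_++w_-)=-\gamma$, the quotient $p/q$ then satisfies \eqref{eq:riccati}.

The matrix $M_\nu$ is real and symmetric with eigenvalues $0$ and $-m_\nu$. Its kernel is spanned by $Y^0_\nu:=(w_+,1)^\top$. If $\Pi_\nu$ is the orthogonal projection onto the kernel, then
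\[
r^{-M_\nu}=\Pi_\nu+r^{m_\nu}(\mathrm{Id}-\Pi_\nu),\qquad 0<r\le1,
\]
has norm one. We define an operator on $\cA^2$ by
\[
(T_\nu Y)(z):=\int_0^1r^{-M_\nu}\,zL'(rz)\,BY(rz)\dd r.
\]
It is a Volterra operator along each radius, so $\norm{T_\nu^j}\le\norm{L'}_\infty^j/j!$. Hence the series
\[
Y_\nu=(p_\nu,q_\nu)^\top:=\sum_{j\ge0}T_\nu^jY^0_\nu
\]
converges uniformly in $\nu$. Its sum is the unique solution of $Y=Y^0_\nu+T_\nu Y$, and it is continuous in $\nu$ because $T_\nu$ is continuous in operator norm. If $zL'BY_\nu=\sum_{j\ge1}f_jz^j$, then $T_\nu Y_\nu=\sum_{j\ge1}(j-M_\nu)^{-1}f_jz^j$. Thus $Y_\nu$ solves \eqref{eq:linear} with $Y_\nu(0)=Y_\nu^0$, which gives (ii).

The vector $Y_\nu$ is non-zero near the origin. Away from the origin, \eqref{eq:linear} is a regular linear system along each radius, up to and including its endpoint on $\T$. This gives (i).

As $\nu\to\infty$, we have $w_+\to1$ and $m_\nu\to\infty$. So $r^{-M_\nu}$ converges in $L^1(0,1)$ to the orthogonal projection onto the span of $(1,1)^\top$, and $T_\nu$ converges in norm. Consequently $Y_\nu\to(f,f)^\top$, where $f(z)=1+\frac12\int_0^zL'f$. This is (iii).
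\end{proof}

We now lower $\nu$ from infinity until the boundary values of $w_\nu$ touch a family of circles determined by $u$. These circles turn out to be invariant under \eqref{eq:riccati}.

\begin{lemma}\label{lem:touch}
There is $\nu\ge a$ such that $w=w_\nu$ is holomorphic in $\D$, smooth on $\overline\D$, and has positive real part there. Moreover, if we write $\log w=u+\phi+\ii\theta$ on $\T$ with real functions $\phi$ and $\theta$, then
\begin{equation}\label{eq:contact}
\nu\cos\theta=a\cosh\phi\qquad\text{on }\T.
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal N$ be the set of all $\nu>0$ for which $q_\nu$ has no zero in $\overline\D$ and
\begin{equation}\label{eq:inside}
2\nu\re w_\nu>a\bigl(\ee^{-u}\abs{w_\nu}^2+\ee^u\bigr)\qquad\text{on }\T.
\end{equation}
This set is open. It contains all large $\nu$, because $w_\nu\to1$ uniformly by Lemma \ref{lem:family}(iii). The right-hand side of \eqref{eq:inside} is at least $2a\abs{w_\nu}$, so $\mathcal N\subset(a,\infty)$. Hence $\nu_*:=\inf\mathcal N\ge a$, and $\nu_*\notin\mathcal N$.

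For $\nu\in\mathcal N$, inequality \eqref{eq:inside} and the maximum principle give
\[
\abs{p_\nu}\le\frac{2\nu}a\ee^{\max u}\abs{q_\nu},\qquad \re w_\nu\ge\frac a{2\nu}\ee^{\min u}\qquad\text{on }\overline\D.
\]
The first bound passes to the limit $\nu_*$. By Lemma \ref{lem:family}(i), it shows that $q_{\nu_*}$ has no zero in $\overline\D$. Then the second bound passes to the limit too.

From now on $\nu=\nu_*$ and $w=w_{\nu_*}$. We have shown that $w\in\cA$ and $\re w>0$, and $w$ is smooth up to $\T$ by \eqref{eq:riccati}. It satisfies \eqref{eq:inside} with $\ge$ in place of $>$. Equality holds at some point, since $\nu_*\notin\mathcal N$. Dividing by $2\abs w$, we see that
\[
Q:=\nu\cos\theta-a\cosh\phi
\]
has a zero on $\T$.

Equation \eqref{eq:riccati} reads $z(\log w)'=h-2\nu\sinh(\log w)$. By \eqref{eq:CR} and \eqref{eq:h}, its real and imaginary parts on $\T$ are
\begin{equation}\label{eq:system}
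\partial_t\theta=2a\sinh u-2\nu\sinh(u+\phi)\cos\theta,\qquad
\partial_t\phi=2\nu\cosh(u+\phi)\sin\theta.
\end{equation}
Using $\sinh u+\cosh(u+\phi)\sinh\phi=\sinh(u+\phi)\cosh\phi$, we obtain
\begin{align*}
\partial_tQ&=-2\nu\sin\theta\,\bigl(a\sinh u-\nu\sinh(u+\phi)\cos\theta+a\cosh(u+\phi)\sinh\phi\bigr)\\
&=2\nu\sin\theta\,\sinh(u+\phi)\,Q.
\end{align*}
So $Q$ solves a homogeneous linear equation and has a zero. Therefore $Q\equiv0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sinh}]
Let $u$ be a non-constant solution, and take $\nu$, $w$, $\phi$ and $\theta$ from Lemma \ref{lem:touch}. We set
\[
v:=u+2\phi=2\log\abs w-u.
\]
Since $\log w$ is holomorphic in $\D$, equations \eqref{eq:CR}, \eqref{eq:system} and \eqref{eq:contact} give
\[
\Lambda\log\abs w=\partial_t\theta=2a\sinh u-2a\sinh(u+\phi)\cosh\phi=a\sinh u-a\sinh v.
\]
Together with \eqref{eq:sinh}, this yields
\[
\Lambda v=-\gamma-2a\sinh v.
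\]
Now $\Lambda v$ is the outer normal derivative of the harmonic extension of $v$. It is non-negative at a maximum of $v$ and non-positive at a minimum. Hence
\[
2a\sinh(\max v)\le-\gamma\le2a\sinh(\min v),
\]
and $v$ is constant.

It follows that $L-2\log w$ is constant in $\D$. In particular, $w$ is not constant and $h=2zw'/w-\gamma$. Inserting this into \eqref{eq:riccati}, we find
\[
zw'=\nu w^2+\gamma w-\nu=\nu(w-w_+)(w-w_-).
\]
As $\re w>0>w_-$, the function $y:=(w-w_+)/(w-w_-)$ is holomorphic in $\D$. It is not identically zero, and it satisfies $zy'=m_\nu y$. Therefore $m:=m_\nu>\gamma$ is an integer and $y$ is a multiple of $z^m$. Note that $-w_+/w_-=k$. After a rotation we have $y=-ksz^m$ with $s>0$, that is,
\[
w=w_+\frac{1-sz^m}{1+ksz^m}.
\]
Since $w$ has no zero in $\overline\D$, we have $s<1$. Thus $u=2\log\abs w-v$ has the form \eqref{eq:explicit}.

It remains to decide which functions \eqref{eq:explicit} are solutions. By \eqref{eq:CR}, they satisfy
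\[
\Lambda u=m\left(\frac{1-k^2s^2}{\abs{1+ksz^m}^2}-\frac{1-s^2}{\abs{1-sz^m}^2}\right).
\]
On $\T$ we have $\abs{1+ksz^m}^2+k\abs{1-sz^m}^2=(1+k)(1+ks^2)$. This expresses both fractions through $\ee^{\pm u}$, with the result
\begin{equation}\label{eq:verification}
\Lambda u=\gamma-\frac{c(m+\gamma)}2\,\frac{1-s^2}{1+ks^2}\,\ee^{-u}+\frac{m-\gamma}{2c}\,\frac{1-k^2s^2}{1+ks^2}\,\ee^{u}.
\end{equation}
The functions $\ee^u$ and $\ee^{-u}$ are linearly independent, so \eqref{eq:sinh} holds if and only if \eqref{eq:parameters} does.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $u=\log\abs G$ belong to a non-circular solution. By \eqref{eq:jump} and Lemma \ref{lem:sign}, the function $u-\frac12\log(A/\abs\lambda)$ is a non-constant solution of \eqref{eq:sinh} with $\gamma=1$ and $a=\sqrt{A\abs\lambda}$. The zero-free function $G$ is determined by $u$ and the condition $G(0)>0$. After a rotation of $\cS$, Theorem \ref{thm:sinh} therefore gives
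\begin{equation}\label{eq:G}
G(z)=c\left(\frac{1-sz^m}{1+ksz^m}\right)^2,\qquad k=\frac{m-1}{m+1},\quad m\ge2,\quad 0<s<1.
\end{equation}
With $b:=s/(m+1)$, this says $\Phi'=c\,\Phi_{m,b}'$. The area constraint fixes $c$. Finally, $\Phi$ is injective on $\T$, which forces $b<b_m^*$ by the elementary Lemma \ref{lem:pinch} below.
\end{proof}

\begin{remark}
For $\gamma=0$, the non-constant solutions of \eqref{eq:sinh} are the rotations of
\[
u=2\log\abs{\frac{1-sz^m}{1+sz^m}},\qquad 2a=m\,\frac{1-s^2}{1+s^2}.
\]
These are Crapper's waves. So the uniqueness theorem of \cite{Okamoto} holds without its positivity hypothesis, once all periods $2\pi/m$ are included.
\end{remark}

\section{Weber numbers along the Crowdy--Wegmann branches}\label{sec:cw}

In this section $m\ge2$, $k=(m-1)/(m+1)$, $s=(m+1)b\in(0,1)$ and $X=s^2$. As in \cite[Sec.~4]{Niebel}, we define polynomials $D_m$ by
\[
D_m(\cos\theta)=\frac2{m-1}\bigl(2m\cot\theta\sin(m\theta)-(m^2+1)\cos(m\theta)\bigr),
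\]
and we put $K_m:=\max_{[-1,1]}\abs{D_m}/(m+1)$. Note that $\abs{D_m(\pm1)}=2(m+1)$. We have $\cot\theta\ge1/\theta-4\theta/\pi^2$ on $(0,\pi/2]$, because $(1/\theta-\cot\theta)/\theta$ is increasing. Taking $\theta=\pi/(2m)$ shows that $K_m\ge8/\pi>5/2$. We may thus define $s_m^*\in(0,1/2)$, $b_m^*$ and $X_m^*$ by
\begin{equation}\label{eq:pinch}
s_m^*+\frac1{s_m^*}=K_m,\qquad b_m^*:=\frac{s_m^*}{m+1},\qquad X_m^*:=(s_m^*)^2<\frac14.
\end{equation}
The next lemma is essentially \cite[Lemma~4.1]{Niebel}. We repeat the argument, since we also need to exclude $b>b_m^*$.

\begin{lemma}\label{lem:pinch}
Let $0<b<1/(m+1)$. Then $\Phi_{m,b}$ is injective on $\T$ if and only if $b<b_m^*$. In that case it is univalent in $\{\abs\zeta>1\}$.
\end{lemma}

\begin{proof}
Let $\zeta_\pm=\ee^{\ii(\varphi\pm\theta)}$ with $0<\theta<\pi$, and let $\xi=\ee^{\ii m\varphi}$. From \eqref{eq:CW} we get
\[
\frac{\Phi_{m,b}(\zeta_+)-\Phi_{m,b}(\zeta_-)}{\zeta_+-\zeta_-}
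=\frac{\xi^2-bD_m(\cos\theta)\xi+s^2}{(\zeta_+^m+ks)(\zeta_-^m+ks)}.
\]
As $s<1$, the number $\xi+s^2/\xi$ is real only for $\xi=\pm1$. So the numerator vanishes for some $\varphi$ if and only if $\abs{D_m(\cos\theta)}=(m+1)(s+1/s)$. Since $s+1/s>2$, the intermediate value theorem shows that such a $\theta$ exists exactly when $s+1/s\le K_m$. The last assertion follows from the argument principle.
\end{proof}

\begin{lemma}\label{lem:bounds}
We have $X_2^*=1/9$, $X_3^*=3-2\sqrt2$ and $X_4^*<0.19$. Moreover, $X_m^*<0.2025$ for $5\le m\le8$, and $X_m^*>1/6$ for $m\ge8$.
\end{lemma}

\begin{proof}
The first polynomials are
\begin{align*}
D_2(y)&=10-4y^2, & D_5(y)&=-128y^5+200y^3-60y,\\
D_3(y)&=24y-16y^3, & D_6(y)&=\tfrac15(-1600y^6+2784y^4-1188y^2+74),\\
D_4(y)&=\tfrac13(-144y^4+208y^2-34), & D_7(y)&=\tfrac13(-2304y^7+4480y^5-2464y^3+336y).
\end{align*}
Hence $K_2=10/3$, $K_3=2\sqrt2$ and $K_4=74/27$, which gives the first three claims. Next,
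\begin{gather*}
D_5(0.9)>16.2,\qquad D_6\bigl(\sqrt{7/8}\bigr)=18.825,\qquad D_7(0.95)>21.39,\\
D_8\bigl(\cos\tfrac\pi{12}\bigr)=\tfrac17(113+32\sqrt3)>24.06.
\end{gather*}
So $K_m>2.673>\frac9{20}+\frac{20}9$ and $s_m^*<\frac9{20}$ for $5\le m\le8$.

Finally, let $\theta\in(0,\pi)$ maximise $\abs{D_m(\cos\theta)}$, and put $\tau:=1+2\cot^2\theta$. The vanishing of the derivative means that $(\cos m\theta,\sin m\theta)$ is parallel to $(\tau-m^2,2m\cot\theta)$. The latter vector has squared length $\tau^2+m^2(m^2-2)$. Inserting this into $D_m$ and using the Cauchy--Schwarz inequality, we obtain
\[
K_m^2=\frac{4(\tau+m^2)^2}{\tau^2+m^2(m^2-2)}\le8+\frac8{m^2-2}.
\]
For $m\ge8$ it follows that $X_m^*+1/X_m^*=K_m^2-2<6+\frac16$.
\end{proof}

Summing the series in \eqref{eq:geometry}, or using \cite[(35)]{WC}, we see that \eqref{eq:G} corresponds to area $\pi$ when
\[
c=\frac{1-k^2X}{\sqrt{N}},\qquad N=N(k,X):=1-2\Bigl(1+\frac1k-k\Bigr)X+(2k^2-1)X^2.
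\]
For $0\le X\le1/4$, the function $N$ decreases in $X$ and is non-decreasing in $k$. Comparing \eqref{eq:verification} with \eqref{eq:jump}, we find that $\cS_{m,b}$ solves \eqref{eq:ofbvp} for exactly one pair $(\We,\lambda)$, namely
\begin{equation}\label{eq:omega}
\We=\omega_m(X):=(m+1)\frac{(1-X)(1-k^2X)}{(1+kX)\sqrt N},\qquad
\lambda=-\frac{m-1}{2c}\,\frac{1-k^2X}{1+kX}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:weber}]
Let $I_m:=\omega_m\bigl((0,X_m^*)\bigr)$. By Theorem \ref{thm:main}, we have to show that
\begin{equation}\label{eq:union}
\bigcup_{m\ge2}I_m=(3,W_3)\cup[W_8,9)\cup[W_9,\infty).
\end{equation}
We consider $\omega_m$ on the interval of all $X\in[0,1/4]$ with $N>0$. There $\omega_m(0)=m+1$ and
\[
\frac{\omega_m'(X)}{\omega_m(X)}=\frac{(1+k)\,C_m(X)}{k(1-X)(1-k^2X)(1+kX)N},
\]
where
\begin{align*}
C_m(X):={}&1-k-k^2+(1+4k-k^2-k^3)X\\
&-k(1+k+2k^2-k^3)X^2-k^2(1+k-k^2-2k^3)X^3.
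\end{align*}
On $[0,1/4]$ we have $C_m'(X)\ge1+2k-6kX-6kX^2>0$. So $\omega_m'$ changes sign at most once, and only from negative to positive. In particular, the maximum of $\omega_m$ over a compact interval is attained at an endpoint.

\emph{The branches $m=2,3$.} Here $C_m(0)>0$, so $\omega_m$ is strictly increasing. Evaluating it at $X_m^*$ gives
\begin{equation}\label{eq:I2}
I_2=(3,30\sqrt2/7),\qquad I_3=(4,W_3).
\end{equation}
Their union is $(3,W_3)$, and $8.18<W_3<8.19$.

\emph{The branches $4\le m\le7$.} Direct evaluation, with $N>0.2$ in each case, gives
\[
\omega_4(0.19)<7.5,\qquad \omega_5(0.2025)<7.7,\qquad \omega_6(0.2025)<7.8,\qquad \omega_7(0.2025)<8.14.
\]
As $\omega_m(0)\le8$, Lemma \ref{lem:bounds} shows that $\omega_m<8.14$ along these branches. Since $c\ge1$ and $X<1/4$, we also have $\omega_m>\frac35(m+1)\ge3$. Thus $I_m\subset(3,W_3)$.

\emph{The branches $m=8,9$.} The cubics $C_8$ and $C_9$ change sign at points
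\[
X_8\in(0.138,0.139),\qquad X_9\in(0.162,0.163).
\]
Both are smaller than $1/6$, so they lie on the respective branches by Lemma \ref{lem:bounds}. The least Weber numbers are therefore the algebraic numbers $W_8:=\omega_8(X_8)$ and $W_9:=\omega_9(X_9)$. Bounding each monotone factor in \eqref{eq:omega} on these two intervals gives $W_8>8.35$ and $W_9>9.04$. Moreover, $W_9\le\omega_9(0.162)<9.07$ and $\omega_8(0.2025)<8.7$. We conclude that
\[
I_8=[W_8,9),\qquad [W_9,10)\subset I_9\subset[W_9,\infty).
\]

\emph{The branches $m\ge10$.} We write $m+1=2/(1-k)$ and regard $k\in[4/5,1)$ as a continuous variable. For $X\le1/4$ we have $N\ge N(4/5,1/4)=0.2925$, and hence
\[
\partial_k\log\omega_m=\frac1{1-k}-\frac{2kX}{1-k^2X}-\frac X{1+kX}-\frac{(1+k^{-2})X+2kX^2}{N}\ge5-\frac23-\frac14-3>0.
\]
So $\omega_m(X)>\omega_9(X)\ge W_9$. On the other hand, $\omega_m(X)/(m+1)$ is non-increasing in $k$. Therefore
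\[
\frac{\omega_m(X_9)}{m+1}\le\frac{W_9}{10}<\frac{10}{11}\le\frac m{m+1}.
\]
Since $X_9<X_m^*$, this gives $[m,m+1)\subset I_m\subset(W_9,\infty)$. The four cases together prove \eqref{eq:union}.
\end{proof}

\section{On the variational problem for Jordan domains}\label{sec:var}

\subsection{A sharp perimeter--capacity inequality}
As in \cite[Sec.~5]{Niebel}, we work with a square root of $G$, and we estimate coefficients of products in the manner of Carleman \cite{Carleman}. The gain comes from separating even and odd coefficients.

\begin{proposition}\label{prop:sharp}
Inequality \eqref{eq:sharp} holds for every $E\in\cJ$. It is an equality if and only if $\partial E$ is a circle or is congruent to $\cS_{2,b}$ for some $0<b<1/9$. Along this branch, the capacity increases strictly from $1$ to $5\sqrt2/3$.
\end{proposition}

\begin{proof}
We write $G=c(1+f)^2$ with $f=\sum_{j\ge2}a_jz^j\in H^2$. Let $f_0$ and $f_1$ be the even and odd parts of $f$, and set $\delta_i:=\norm{f_i}_{H^2}^2$ and $\delta:=\delta_0+\delta_1$. We denote the $j$-th Taylor coefficient of a function $g$ by $[g]_j$. By \eqref{eq:geometry},
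\[
\cP(E)=2\pi c(1+\delta),\qquad \eta:=1-c^{-2}=\sum_{j\ge2}\frac{\abs{[(1+f)^2]_j}^2}{j-1}.
\]
Inequality \eqref{eq:sharp} says that $(\delta+4)^2\ge18-2c^{-2}$, that is,
\begin{equation}\label{eq:eta}
\eta\le4\delta+\tfrac12\delta^2.
\end{equation}
For $\delta\ge1$ this holds strictly, so let $\delta<1$.

The odd part of $(1+f)^2$ is $2f_1(1+f_0)$. For odd $j\ge3$, the coefficient $[f_1(1+f_0)]_j$ is a sum of $(j-1)/2$ products. By the Cauchy--Schwarz inequality, the odd indices contribute at most $2\delta_1(1+\delta_0)$ to $\eta$.

The even part of $(1+f)^2$ is $1+2f_0+g$, where $g:=f_0^2+f_1^2$. The index $j=2$ contributes $4\abs{a_2}^2$. For even $j\ge4$,
\begin{equation}\label{eq:CS}
\frac{\abs{2a_j+[g]_j}^2}{j-1}\le4\abs{a_j}^2+\frac{\abs{[g]_j}^2}{j-2},
\end{equation}
with equality if and only if $[g]_j=2(j-2)a_j$. Each coefficient $[f_i^2]_j$ is a sum of at most $(j-2)/2$ products, so $\sum_{j\ge4}\abs{[f_i^2]_j}^2/(j-2)\le\delta_i^2/2$. By the triangle inequality, $\sum_{j\ge4}\abs{[g]_j}^2/(j-2)\le\delta^2/2$. Altogether,
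\[
\eta\le4\delta_0+\tfrac12\delta^2+2\delta_1(1+\delta_0)=4\delta+\tfrac12\delta^2-2\delta_1(1-\delta_0),
\]
which proves \eqref{eq:eta}.

Equality forces $f_1=0$ and equality in \eqref{eq:CS}. This determines all coefficients recursively from $a_2=:-4b$, and we find
\[
1+f=\frac{1-3bz^2}{1+bz^2},\qquad \delta=\frac{16\abs b^2}{1-\abs b^2},\qquad \eta=\frac{64\abs b^2(1+\abs b^2)}{(1-\abs b^2)^2}.
\]
After a rotation $b\ge0$. Since $\eta<1$, we have $b<1/8$, and then $b<b_2^*=1/9$ by Lemmas \ref{lem:pinch} and \ref{lem:bounds}. Conversely, these values of $\delta$ and $\eta$ give equality in \eqref{eq:eta}. As $b$ runs from $0$ to $1/9$, the number $\eta$ increases strictly from $0$ to $41/50$. This gives the range of $c$.
\end{proof}

\subsection{Minimisers are smooth bubbles}
To remove the area constraint, we extend $\F_{\We}$ to sets of any area so that it is invariant under dilations. With $A=\We/2$, the extension is
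\[
\widetilde\F(E):=\cP(E)\sqrt{\pi/\abs E}-2\pi A\log\capa(E)+\pi A\log(\abs E/\pi).
\]
At $\abs E=\pi$, its partial derivative with respect to the area is $-\lambda$, where $\lambda:=\cP(E)/(2\pi)-A$. For solutions of \eqref{eq:ofbvp} this is the constant in the jump condition, as we saw in the proof of Lemma \ref{lem:sign}.

We use three classical facts from \cite[Chs.~2 and~5]{Duren}. By Smirnov's theorem, the quotient of an $H^1$ function by an outer function lies in $H^p$ if its boundary values lie in $L^p$. By the Hardy--Littlewood theorem, a holomorphic function with $\abs{f'(z)}\le C(1-\abs z)^{\beta-1}$, $0<\beta<1$, lies in $C^{0,\beta}(\overline\D)$. By Privalov's theorem, harmonic conjugation preserves $C^{j,\beta}(\T)$.

\begin{proposition}\label{prop:regular}
Let $\We>0$, and let $E$ minimise $\F_{\We}$ in $\cJ$. Then $\cS=\partial E$ is smooth and solves \eqref{eq:ofbvp} with Weber number $\We$.
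\end{proposition}

\begin{proof}
We may assume that $0$ is an interior point of $E$. Put $\chi(z):=\Phi(1/z)$.

\emph{Step 1: the first variation.} Let $\mu$ be the equilibrium measure of $E$, which is carried by $\cS$, and let $\mathcal C(y):=\int(y-x)^{-1}\dd\mu(x)$ for $y\notin\cS$. The potential $\int\log\abs{y-x}\dd\mu(x)$ equals $\log c$ inside $\cS$ and $\log c+\log\abs{\Phi^{-1}(y)}$ outside. Hence $\mathcal C=0$ inside, and $\mathcal C(\chi(z))=z/G(z)$.

Fix $y\notin\cS$ and a smooth compactly supported function $V$ with $V(x)=1/(y-x)$ near $\cS$. For small $\varepsilon\in\CC$, let $E_\varepsilon$ be the image of $E$ under the diffeomorphism $x\mapsto x+\varepsilon V(x)$. We orient $\cS$ anticlockwise, so that $\dd\cH^1=-\ii\bar n\dd x$ and $\abs E=\frac1{2\ii}\int_\cS\bar x\dd x$. Up to errors of order $\abs\varepsilon^2$,
\begin{gather*}
\cP(E_\varepsilon)-\cP(E)=\re\Bigl(-\ii\varepsilon\int_\cS\bar nV'\dd x\Bigr),\qquad
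\abs{E_\varepsilon}-\pi=\re\Bigl(-\ii\varepsilon\int_\cS\bar xV'\dd x\Bigr),\\
\log\capa(E_\varepsilon)-\log\capa(E)\ge\re\bigl(\varepsilon\,\mathcal C(y)^2\bigr).
\end{gather*}
For the last line, we use the image of $\mu$ as a trial measure and note that the difference quotient of $V$ between $x,x'\in\cS$ is $V(x)V(x')$. Since $\widetilde\F(E_\varepsilon)\ge\widetilde\F(E)$ and the argument of $\varepsilon$ is arbitrary,
\[
\frac1{2\pi\ii}\int_\cS\frac{\bar n-\lambda\bar x}{(x-y)^2}\dd x=A\,\mathcal C(y)^2.
\]
The formula for $n$ in \eqref{eq:normal} holds almost everywhere. The substitution $x=\chi(z)$ reverses the orientation, and it gives
\begin{equation}\label{eq:EL}
\frac1{2\pi\ii}\int_\T\frac{J(z)\dd z}{z^2(\chi(z)-y)^2}=A\,\mathcal C(y)^2,\qquad J:=z\abs G-\lambda\bar\chi G\in L^1(\T).
\end{equation}
Expanding at $y=0$, we find $\int_\T J(z\chi)^{-2}\chi^{-j}\dd z=0$ for all $j\ge0$. The function $z\chi$ is invertible in $\cA$. Moreover, $1/\chi$ maps $\overline\D$ homeomorphically onto a closed Jordan domain, so polynomials in $1/\chi$ are dense in $\cA$ by Mergelyan's theorem. Hence $\int_\T Jz^j\dd z=0$ for all $j\ge0$, which means $J\in H^1$.

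For $y=\chi(z)$ with $0<\abs z<1$, the residue theorem evaluates the left-hand side of \eqref{eq:EL} as $z^2(J/G)'/G$. Thus $(J/G)'=A/G$, or equivalently
\begin{equation}\label{eq:J}
J'-J\,\frac{G'}G=A\qquad\text{in }\D.
\end{equation}

\emph{Step 2: H\"older continuity of $\abs G$.} We factor $G=IO^2$, with $I$ inner and $O\in H^2$ outer. The boundary values of $J/O$ are $z\bar O-\lambda\bar\chi IO$, so $J/O\in H^2$ by Smirnov's theorem. Let $P_-$ be the projection onto negative frequencies. Then
\begin{equation}\label{eq:hankel}
z\bar O=\overline{O(0)}\,z+\overline{O'(0)}+\lambda P_-(\bar\chi IO)\qquad\text{on }\T.
\end{equation}
We write $\bar\chi$ as a trigonometric polynomial plus a uniformly small remainder $\chi_1$. The polynomial contributes only finitely many frequencies to \eqref{eq:hankel}. Hence $O-TO$ is a trigonometric polynomial, where $Tf:=\lambda z\overline{P_-(\chi_1If)}$. If $\chi_1$ is small enough, $T$ is a contraction on both $L^2$ and $L^8$. It follows that $O\in L^8$, and in the same way $O\in L^p$ for every $p<\infty$. As $\abs{\partial_t\chi}=\abs O^2$, we obtain $\chi\in C^{0,7/8}(\T)$.

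The function $P_-(\bar\chi IO)$ is the trace of the Cauchy integral $K(\zeta)=\frac1{2\pi\ii}\int_\T\bar\chi IO\,(\zeta-z)^{-1}\dd z$, $\abs\zeta>1$. Since $IO\in H^2$, we may subtract the constant $\bar\chi(\zeta/\abs\zeta)$ from $\bar\chi$ in the integral for $K'(\zeta)$. H\"older's inequality then gives
\[
\abs{K'(\zeta)}\le C\int_0^{2\pi}\abs{\zeta-\ee^{\ii t}}^{-9/8}\abs{O(\ee^{\ii t})}\dd t\le C\norm O_{L^8}(\abs\zeta-1)^{-1/4}.
\]
By the Hardy--Littlewood theorem and \eqref{eq:hankel}, we have $O\in C^{0,3/4}(\T)$. In particular, $G$ and $J$ are bounded.

\emph{Step 3: smoothness.} For $z_0\in\T$, the function $J_0:=J+\lambda\overline{\chi(z_0)}G$ also solves \eqref{eq:J}. Its boundary values are $z\abs O^2-\lambda(\bar\chi-\overline{\chi(z_0)})IO^2$. Hence, with $C$ independent of $z_0$,
\[
\bigl|J_0(z)-z_0\abs{O(z_0)}^2\bigr|\le C\abs{z-z_0}^\beta
\]
almost everywhere on $\T$. Here $\beta=3/4$ in general, and we may take $\beta=3/2$ if $O(z_0)=0$. The estimate extends to $\D$, because $(1-\bar z_0z)^\beta$ is outer. Cauchy's estimate then gives $\abs{J_0'(rz_0)}\le C(1-r)^{\beta-1}$.

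We have $G=(z\chi)^2(1/\chi)'$, where $1/\chi$ is univalent and $z\chi$ is invertible in $\cA$. So Koebe's distortion theorem gives $\abs{G'/G}\le C/(1-\abs z)$. If $O(z_0)=0$, then \eqref{eq:J} for $J_0$ at the point $rz_0$ would give $A\le C(1-r)^{1/2}$ for all $r<1$. This contradicts $A>0$, so $\min_\T\abs O>0$. For $r$ close to $1$, uniformly in $z_0$, we now obtain
\[
\abs{\frac{G'}G(rz_0)}=\abs{\frac{J_0'(rz_0)-A}{J_0(rz_0)}}\le C(1-r)^{-1/4}.
\]
Therefore $L:=\log G$ lies in $C^{0,3/4}(\overline\D)$. By the definition of $J$,
\begin{equation}\label{eq:droplet}
z\,\ee^{-\ii\im L}=J/G+\lambda\bar\chi\qquad\text{on }\T.
\end{equation}
Recall that $(J/G)'=A\ee^{-L}$ and $\chi'=-z^{-2}\ee^L$. If $L\in C^{j,3/4}$, then the right-hand side of \eqref{eq:droplet} lies in $C^{j+1,3/4}$. So does $\im L$, and hence $L$ by Privalov's theorem. By induction, $L$ and $\cS$ are smooth. Finally, we apply $-\ii\partial_t$ to \eqref{eq:droplet} and divide by $z\ee^{-\ii\im L}$. This gives \eqref{eq:jump} for $u=\re L$.
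\end{proof}

\subsection{The branches with \texorpdfstring{$m\ge3$}{m>=3} do not minimise}

\begin{lemma}\label{lem:unstable}
Let $m\ge3$ and $0<b<b_m^*$, and let $\We$ be the Weber number of $\cS_{m,b}$. Then the set $E$ bounded by $\cS_{m,b}$ does not minimise $\F_{\We}$ in $\cJ$.
\end{lemma}

\begin{proof}
Let $F$ be the square root of the function \eqref{eq:G} with $F(0)=\sqrt c$. For small real $\varepsilon$, put
\[
G_\varepsilon:=(F+\ii\varepsilon z^2)^2=G+2\ii\varepsilon z^2F-\varepsilon^2z^4.
\]
This function has no linear term, so $G_\varepsilon(1/\zeta)$ has a single-valued primitive. We choose it $C^1$-close to $\Phi$ on $\T$. It is then injective on $\T$, and hence it is the exterior map of a smooth closed Jordan domain $E_\varepsilon$ of capacity $c$.

Both $F$ and $G$ are power series in $z^m$. So $F$ has no $z^2$ term, and $z^2F$ has no frequency in common with $G$. Also $G_4<0$ if $m=4$, and $G_4=0$ otherwise. From \eqref{eq:geometry} we get
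\[
\cP(E_\varepsilon)=\cP(E)+2\pi\varepsilon^2,\qquad \abs{E_\varepsilon}=\pi-\pi d\varepsilon^2+O(\varepsilon^3)
\]
for some $d\ge4c$. By \eqref{eq:omega} and $X<1/4$, we have $-\lambda c\ge\frac{m-1}2\cdot\frac35>\frac12$. Therefore
\[
\widetilde\F(E_\varepsilon)-\widetilde\F(E)=\pi(2+\lambda d)\varepsilon^2+O(\varepsilon^3)
\]
is negative for small $\varepsilon\ne0$.
\end{proof}

\subsection{Conclusion of the existence threshold}

\begin{proof}[Proof of Theorem \ref{thm:var}]
Every $E\in\cJ$ has $c=\capa(E)\ge1$ by \eqref{eq:geometry}. Proposition \ref{prop:sharp} gives
\[
\F_{\We}(E)\ge f(c):=2\pi\bigl(\sqrt{18c^2-2}-3c\bigr)-\pi\We\log c.
\]
We have $cf'(c)=\pi(g(c)-\We)$, where
\[
g(c):=\frac{36c^2}{\sqrt{18c^2-2}}-6c,\qquad
g'(c)=\frac{648c^3-144c}{(18c^2-2)^{3/2}}-6\ge\frac{504}{18^{3/2}}-6>0.
\]
Moreover, $g(1)=3$ and $g(5\sqrt2/3)=30\sqrt2/7$.

For $\We\le3$, the minimum of $f$ on $[1,\infty)$ is at $c=1$, and we recover the minimality of the disc. For $3<\We<30\sqrt2/7$, the function $f$ has a unique minimum point, and it lies in $(1,5\sqrt2/3)$. By Proposition \ref{prop:sharp}, the minimisers of $\F_{\We}$ are exactly the sets congruent to the two-fold bubble of this capacity. Its Weber number is $\We$ by Proposition \ref{prop:regular}.

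Now let $\We\ge30\sqrt2/7$, and suppose that a minimiser exists. By Proposition \ref{prop:regular} and Theorem \ref{thm:main}, its boundary is a circle or is congruent to a curve $\cS_{m,b}$ with Weber number $\We$. It is not a circle, since $f'(1)<0$ and so two-fold bubbles close to the disc have less energy. The case $m=2$ is excluded by \eqref{eq:I2}, and the case $m\ge3$ by Lemma \ref{lem:unstable}. Hence there is no minimiser.
\end{proof}

\begin{remark}
The curve $\cS_{2,b}$ is convex exactly when $b\le(2\sqrt{13}-7)/3$; see \cite[Sec.~4]{HW}. Theorem \ref{thm:var} therefore also identifies the minimiser among convex sets for
\[
3<\We\le\omega_2\bigl(101-28\sqrt{13}\bigr)\approx3.429.
\]
We do not determine the minimisers among convex sets for larger Weber numbers.
\end{remark}

\end{document}
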